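\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{acorollary}[atheorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\MCG}{\mathfrak M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\odd}{S_{\mathrm{odd}}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Heisenberg homology and Anosov representations\\ of convex cocompact subgroups of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

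\begin{abstract}
We study the action of mapping class groups on the homology of coloured configuration spaces, with coefficients in a Schr\"odinger representation of a finite Heisenberg group. When the number of points is large, all pseudo-Anosov classes whose axes stay in a given compact part of moduli space act with a simple leading eigenvalue and a uniform spectral gap. It follows that every convex cocompact subgroup of a mapping class group is projective Anosov under an integral representation of the whole mapping class group. Such a subgroup therefore also acts convex cocompactly on a strictly convex projective domain.
\end{abstract}

\section*{Introduction}

Braid groups act on the twisted homology of configuration spaces of a punctured disc \cite{Law}. Bigelow \cite{Big} and Krammer \cite{Kra} proved that this action is faithful for configurations of two points. No faithful finite-dimensional representation is known for the mapping class group $\MCG(\Sigma)$ of a surface of genus at least $3$.

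Blanchet, Palmer and Shaukat \cite{BPS} proposed to attack this problem with local systems coming from Heisenberg groups. Their representations contain non-semisimple quantum representations \cite{DRM}. Over the Heisenberg group ring, they are faithful on a pure braid subgroup \cite{DM}. The proofs of faithfulness just mentioned isolate a leading monomial in a transcendental parameter. That parameter is lost in finite dimensions, where the centre of the Heisenberg group acts with roots of unity as eigenvalues.

We develop a substitute that works at a root of unity, in every genus. It applies to the thick part of moduli space, and there it gives a uniform spectral gap.

\paragraph{A uniform spectral gap.}
Let $\Sigma$ be closed and oriented, of genus $g\geq2$. For even $n$ and $k$, we define in \S\ref{s:system} a representation
\[
\rho_{n,k}\colon\MCG(\Sigma)\longrightarrow GL\bigl(H^{BM}_N(\cC_{n,k};\cL)/\text{torsion}\bigr),\qquad N=2n+(n+1)k .
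\]
Here $\cC_{n,k}$ is a finite cover of a space of configurations of $N$ coloured points, and $\cL$ is a local system of infinite cyclic groups. A pseudo-Anosov class $f$ is \emph{$\epsilon$-cobounded} if every hyperbolic surface on its Teichm\"uller axis has systole at least $\epsilon$. We write $\lambda(f)$ for its stretch factor, and $\mu_1,\mu_2,\dots$ for the eigenvalues of a matrix in order of decreasing modulus.

\begin{atheorem}\label{A}
There is an even $n=n(g)$ with the following property. For every $\epsilon>0$ and every sufficiently large even $k$, there is $c>0$ such that
\[
|\mu_1(\rho_{n,k}(f))|\;\geq\;\lambda(f)^c\,|\mu_2(\rho_{n,k}(f))|
\]
for all $\epsilon$-cobounded pseudo-Anosov classes $f\in\MCG(\Sigma)$.
\end{atheorem}

\paragraph{Anosov representations.}
Convex cocompact Kleinian groups have been generalised in two directions. Farb and Mosher \cite{FM} call a finitely generated subgroup of $\MCG(\Sigma)$ \emph{convex cocompact} if it has a quasiconvex orbit in Teichm\"uller space. In Lie groups of higher rank, the corresponding notion is that of an Anosov representation \cite{Lab,GW}. By \cite{KLP,BoPS}, a representation $\rho\colon G\to GL_d(\R)$ of a finitely generated group is \emph{projective Anosov} if and only if the ratio of the two largest singular values of $\rho(\gamma)$ grows exponentially in the word length of $\gamma$. Such a representation is a quasi-isometric embedding, is stable under deformation, and embeds $\partial G$ in projective space. We show that the first generalisation is a case of the second.

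\begin{atheorem}\label{B}
Let $\Sigma$ be a closed oriented surface with a finite, possibly empty, set of punctures, and with negative Euler characteristic. There is a sequence of representations $\rho_j\colon\MCG(\Sigma)\to GL_{d_j}(\Z)$ such that, for every convex cocompact subgroup $G$, the restriction $\rho_j|_G$ is projective Anosov for all large $j$.

Conversely, let $G$ be a finitely generated subgroup whose elements of infinite order are pseudo-Anosov. If some $\rho_j|_G$ is projective Anosov, then $G$ is convex cocompact.
\end{atheorem}

The converse is a direct consequence of \cite{BBKL}.

\begin{acorollary}\label{C}
Every infinite convex cocompact subgroup of a mapping class group acts faithfully and convex cocompactly, by integral projective transformations, on a strictly convex domain with $C^1$ boundary in a real projective space.
\end{acorollary}

\paragraph{The method.}
The homology of the double cover that orients the invariant foliations of $f$ detects $\lambda(f)$. This was used for the Burau and Jones representations in \cite{BB,EJ}. Unbranched covers detect an eigenvalue off the unit circle \cite{Had,Liu}, but in general not $\lambda(f)$ \cite{McM}. In these results the choice of cover, or the validity of the statement, depends on $f$.

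We let the branch points move. The Lefschetz number of $f$ is then, up to smaller terms, a sum
\[
\sum_b \operatorname{ind}(b)\prod_\chi A_\chi(b)^k
\]
over fixed configurations $b$ of branch points, where the $A_\chi(b)$ are twisted Lefschetz numbers on $\Sigma$. For large $k$, the sum concentrates on those $b$ whose double covers nearly orient the foliations. The colours $\chi$ are chosen so that this forces the branch points to coincide in pairs. The index is then a square, and the dominant terms cannot cancel.

To make this uniform in $f$, we adapt four classical ideas: Peierls' estimate, Bowen's specification property, path switching as in \cite{GV}, and the avalanche principle \cite{GS}.

\paragraph{What is not proved.}
We do not prove that any $\rho_{n,k}$ is faithful on the whole group, and we do not settle the linearity of $\MCG(\Sigma)$. Our lower bound on $k$ depends on $\epsilon$.

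\paragraph{Outline.}
In \S\ref{s:system} we construct the representations, and in \S\ref{s:flat} we set up the flat geometry. In \S\ref{s:probe} we study one point in the presence of given branch points. In \S\ref{s:surgery} we join configurations of branch points at small cost. In \S\ref{s:partition} we prove a spectral gap for a transfer operator, and in \S\ref{s:homology} we carry it over to homology. Theorem \ref{B} and Corollary \ref{C} are proved in \S\ref{s:anosov}. Appendix A contains the linear algebra.

\section{A Heisenberg local system on coloured configurations}\label{s:system}

Until \S\ref{s:anosov}, $\Sigma$ is closed of genus $g\geq2$, and $n,k$ are even.

A \emph{sign system} for $P\in\Sigma^n$ is a local system $L$ of infinite cyclic groups on $\Sigma\setminus P$, with monodromy $(-1)^m$ around a point that occurs $m$ times in $P$. The isomorphism classes form a torsor under $H^1(\Sigma;\Z/2)$. A sign system is determined by its restriction to the complement of small discs containing $P$. It can therefore be transported along any path in $\Sigma^n$, collisions included.

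Consider $2n$ \emph{branch points} $p_1,p_1',\dots,p_n,p_n'$ and the \emph{colours} $\chi=0,\dots,n$. Put $P^0=(p_1,\dots,p_n)$. For $i\geq1$, let $P^i$ be $P^0$ with $p_i$ replaced by its \emph{twin} $p_i'$. Let $B$ be the space of tuples
\[
b=(p_1,p_1',\dots,p_n,p_n';L^0,\dots,L^n),
\]
where $L^\chi$ is an isomorphism class of sign systems for $P^\chi$. It is a finite cover of $\Sigma^{2n}$.

Now add $k$ \emph{probes} of each colour, $K=(n+1)k$ in all. Define
\[
\cC=\cC_{n,k}=\{(b,(x_{\chi,j}))\in B\times\Sigma^K\mid x_{\chi,j}\notin P^\chi\},\qquad
\cL_{(b,x)}=\bigotimes_{\chi=0}^n\bigotimes_{j=1}^kL^\chi_{x_{\chi,j}} .
\]
The only automorphisms of $L^\chi$ are $\pm1$, and $k$ is even, so $\cL$ is a canonically defined local system. Homeomorphisms of $\Sigma$ act on $(\cC,\cL)$, and isotopies induce proper isotopies. Hence $\MCG(\Sigma)$ acts on the finitely generated group $H^{BM}_*(\cC;\cL)$. This defines $\rho_{n,k}$.

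\begin{remark}
Push $\cL$ forward to the configuration space in $\Sigma^N$. Moving a branch point around a loop translates the sign systems, and moving a probe around a loop multiplies by a character. When the two points interact, the commutator of these operations is $-1$ to the intersection number of the loops. The coefficients are thus a Schr\"odinger representation of a finite Heisenberg group, a coloured analogue of those in \cite[\S5.4]{BPS}.
\end{remark}

\section{Flat geometry along a cobounded axis}\label{s:flat}

Let $f$ be an $\epsilon$-cobounded pseudo-Anosov map. We use its flat structure of area $1$, in which $f$ stretches horizontal lengths by $\lambda$. Let $S$ be the singular set, and let $\odd$ be the set of singularities with an odd number of prongs.

The inequality of Theorem \ref{A} is unchanged when $f$ is replaced by a power. So we assume that $f$ fixes every prong, and that $\lambda=\sigma^\ell$ with $\sigma\in[2,4]$ and $\ell\in\mathbb N$.

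Let $d_t$ be the metric obtained by multiplying horizontal lengths by $\sigma^t$ and vertical lengths by $\sigma^{-t}$. We call $t$ the \emph{time}. All these metrics have the same geodesics, and $f$ is an isometry from $d_{t+\ell}$ to $d_t$. They lie in a compact set of flat surfaces that depends only on $g$ and $\epsilon$. So there is a uniform $r_0>0$ such that all balls of radius $10r_0$ are convex CAT(0) discs.

\begin{notation}
The letters $C,c$ denote positive constants depending only on $g,\epsilon,n$, and $C_g$ depends only on $g$. Time intervals $I=[s,t]$ have integer endpoints, and $|I|=t-s$. We write $I_{(R)}=[s+R,t-R]$.
\end{notation}

\begin{lemma}\label{l:equi}
For every $\eta>0$ there is $C_\eta$ such that every vertical segment $\alpha$ and horizontal segment $\beta$ satisfy
\[
\bigl|\#(\alpha\cap\beta)-|\alpha||\beta|\bigr|\leq\eta|\alpha||\beta|+C_\eta .
\]
\end{lemma}
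\begin{proof}
The product $|\alpha||\beta|$ does not depend on time. Choose a time at which the two lengths are comparable, and cut both segments into pieces shorter than $r_0$. Two pieces meet at most once, so $\#(\alpha\cap\beta)\leq C(1+|\alpha||\beta|)$.

Suppose that the lemma fails along a sequence of surfaces and segments. Choose times so that $|\beta|\in[1,4]$. Then $|\alpha|\to\infty$. A subsequence of the surfaces converges to a flat surface whose whole Teichm\"uller geodesic is $\epsilon$-thick. Its vertical foliation is uniquely ergodic by Masur's criterion \cite{Mas}.

A geodesic of length at least $1$ spends a proportion $O(r)$ of its length in any ball of radius $r$. So a limit of the normalised length measures on $\alpha$ gives no mass to the singularities. Away from them it is invariant along vertical leaves, and it has bounded density by the upper bound above. It is therefore the area measure. This gives the expected count on the parts of $\beta$ that stay away from the singularities of the limit. The upper bound shows that the other parts are negligible, a contradiction.
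\end{proof}

\begin{lemma}\label{l:rect}
For $t\in\Z$ there are decompositions $\cR_t$ of $\Sigma$ into at most $C$ open rectangles, of $d_t$-diameter at most $r_0$ and $d_t$-height at least $c$, with $f(\cR_{t+\ell})=\cR_t$. The sides lie on separatrices and contain $S$. As $t$ increases, the union of the vertical sides increases and the union of the horizontal sides decreases.
\end{lemma}
\begin{proof}
Choose a horizontal separatrix and a vertical separatrix $\gamma$ at one singularity. Follow $\gamma$ until it first meets the initial horizontal segment of $d_t$-length $r_0$. Let $J_t$ be the initial horizontal segment ending at that point. Then $J_{t+1}\subset J_t$.

By Lemma \ref{l:equi}, this piece of $\gamma$ has $d_t$-length at most $C$. Together with $J_t$ it forms an essential loop, which is short at no time. Hence $J_t$ has $d_t$-length at least $c$.

Let $W_t$ be the union of the vertical separatrices, each stopped when it first meets the interior of $J_t$. Then $W_t\subset W_{t+1}$. The complement of $J_t\cup W_t$ consists of the rectangles of the first return map to $J_t$, whose $d_t$-heights lie in $[c,C]$. Let $\cR_t$ be cut out by $J_{t-A}\cup W_{t+A}$, for a large constant $A$. Lemma \ref{l:equi} bounds the number of pieces.
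\end{proof}

We orient the horizontal direction of every rectangle, equivariantly under $f$.

An \emph{$I$-cell}, for $I=[s,t]$, is a component of the complement of the horizontal sides of $\cR_s$ and the vertical sides of $\cR_t$. It has the full height of a rectangle of $\cR_s$ and the full width of a rectangle of $\cR_t$. Its \emph{sign} is $+1$ if the orientations of these two rectangles agree on it, and $-1$ otherwise. For $s\leq u\leq t$, an $[s,t]$-cell is the same thing as an $[s,u]$-cell and a $[u,t]$-cell lying in one rectangle of $\cR_u$. Signs multiply under this concatenation.

Two points are \emph{$I$-close} if their $d_u$-distance is at most $r_0$ for all integers $u\in I$. The shortest geodesic between them is then the same for consecutive $u$, hence for all $u\in I$. Its $d_u$-length is at most $r_0(\sigma^{s-u}+\sigma^{u-t})$.

\begin{lemma}\label{l:close}
The points that are $I$-close to some point of a given $I$-cell lie in at most $C$ different $I$-cells.
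\end{lemma}
\begin{proof}
In the universal cover, these points lie in the intersection of a $d_s$-ball and a $d_t$-ball of radius $2r_0$. This set is convex. Only boundedly many horizontal sides of $\cR_s$ meet the first ball, and only boundedly many vertical sides of $\cR_t$ meet the second. So the set is cut by boundedly many geodesic segments.
\end{proof}

\section{The transfer operator of one probe}\label{s:probe}

Let $L$ be a sign system for $P\in\Sigma^n$. Let $O$ be the orientation local system of the horizontal foliation, and put $\Theta=L\otimes O\otimes\R$ on $\Sigma\setminus(P\cup S)$. The holonomy of $\Theta$ is given by intersection with a mod $2$ chain whose boundary is $P+\odd$. Let $\kappa_u=\kappa_u(P,L)$ be the least $d_u$-length of such a chain. It measures how far $L$ is from orienting the foliation at time $u$, and $\kappa_{u\pm1}\leq4\kappa_u$.

\begin{remark}\label{r:short}
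A chain of $d_u$-length at most $r_0/10$ with boundary $P+\odd$ determines a sign system. Short cycles are null-homologous, so this sign system does not depend on the chain. For the same reason it is the same at consecutive times at which such chains exist, and it is compatible with transport along short paths.
\end{remark}

Assume for now that the points of $P$ are distinct and avoid all sides. A \emph{slot} at time $t$ is a rectangle of $\cR_t$, together with a partition of the points of $P$ in it into a left set and a right set. It determines a class of paths that cross the rectangle from bottom to top, and a line of flat sections of $\Theta$ along these paths. We allow all partitions, even those not realised by a vertical segment. Let $E_t$ be the direct sum of these lines, with the supremum norm. Then $\dim E_t\leq C$.

Let $I=[s,t]$, and let $a$ be a slot in a rectangle $U\in\cR_t$. This rectangle is a stack of $I$-cells $Q$. The part of a path for $a$ that lies in $Q$ defines a slot $a_Q$ at time $s$. Identifying the lines by parallel transport, and writing $h$ for height, define
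\[
M_I\colon E_s\to E_t,\qquad (M_I\psi)(a)=\sum_{Q\subset U}\frac{h(Q)}{h(U)}\,\psi(a_Q).
\]
Then $\|M_I\|\leq1$ and $M_{[s,t]}=M_{[u,t]}M_{[s,u]}$.

Transport across a cell equals transport along its left side, times $-1$ for each point on the left of the path. Hence $E_t$ and $M_I$ do not change when the points of $P$ move within their rectangles and their $I$-cells respectively. In particular, they are defined when points coincide.

A vector $\psi\in E_s$ defines a section $\tilde\psi$ of $\Theta$ almost everywhere. It is flat on each rectangle of $\cR_s$ cut along the vertical segments through $P$. A path for the slot $a$ can be chosen to follow a vertical segment $\alpha$ across $U$, except in at most $n$ cells. So, for $\|\psi\|\leq1$,
\begin{equation}\label{e:avg}
(M_I\psi)(a)=\frac1{|\alpha|}\int_\alpha\tilde\psi\,v+O(\sigma^{-|I|}),
\end{equation}
where $v$ is a unit section along $\alpha$ that is flat except at $n$ points or fewer.

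The quantity $\Delta(A)$ used below is defined in Appendix A. It measures how far $A$ is from having rank one.

\begin{proposition}\label{p:probe}
There is a constant $\delta_0\in(0,r_0/100)$ such that the following hold.
\begin{enumerate}
\item[(a)] For every $\eta>0$ there are $R$ and $\eta'>0$ such that $\kappa_u>\eta$ implies $\|M_{[u-R,u+R]}\|\leq1-\eta'$.
\item[(b)] $\|M_I\|\geq1-C\sum_{u\in I}\kappa_u$.
\item[(c)] Suppose that $\kappa\leq2\delta_0$ on the adjacent intervals $I$ and $J$. Then
\[
\|M_I\|\geq c\,\sigma^{-|I|/4},\qquad \Delta(M_I)\leq Ce^{-c|I|}\|M_I\|^2,\qquad \|M_{I\cup J}\|\geq c\,\|M_I\|\,\|M_J\| .
\]
If instead a final part of $I$ is an initial part of $J$, then
\[
\|M_{I\cup J}\|\geq(1-Ce^{-c|I\cap J|})\|M_I\|\,\|M_J\| .
\]
\item[(d)] Suppose that $(P,L)$ and $(P',L')$ both have $\kappa\leq2\delta_0$ on $I$, and that corresponding points are $I$-close. If $|I|\geq2R$, then
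\[
\|M_I(P',L')\|\leq(1+C\sigma^{-R})\,\|M_{I_{(R)}}(P,L)\| .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(a) We work in the metric $d_u$. Suppose that the norm exceeds $1-\eta'$. By \eqref{e:avg} there are $\psi,\alpha,v$ such that $\tilde\psi v>0$ outside a proportion $O(\eta'+\sigma^{-R})$ of $\alpha$. The length of $\alpha$ is comparable to $\sigma^R$. Along a generic horizontal leaf, $\tilde\psi$ is flat except where the leaf crosses a set of vertical segments of total length $O(\sigma^{-R})$.

Fix a small $\zeta>0$. Choose a graph made of at most $C_\zeta$ horizontal and vertical segments, each shorter than $\zeta/10$ and at distance at least $\zeta/2$ from $P\cup S$. We may do this so that every loop at distance at least $\zeta$ from $P\cup S$ can be homotoped into the graph.

Take a simple cycle in this graph and perturb it at random. Move each horizontal side by a uniformly chosen amount less than $\zeta/100$. Move each vertical side onto a uniformly chosen strand of $\alpha$ within distance $\zeta/100$. By Lemma \ref{l:equi} there are at least $c_\zeta\sigma^R$ such strands. So each corner is distributed on $\alpha$ with density at most $C_\zeta$.

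If $\eta'$ is small and $R$ is large, then with positive probability three things hold: $\tilde\psi v>0$ at all corners, $\tilde\psi$ is flat on all horizontal sides, and $v$ is flat on all vertical sides. The cycle then has trivial holonomy.

Thus $\Theta$ is trivial outside the $\zeta$-neighbourhood of $P\cup S$. By duality, its chain can be chosen in that neighbourhood, whose components have diameter at most $C\zeta$. Hence $\kappa_u\leq C\zeta$, and we take $\zeta<\eta/C$.

(b) We may assume that all the $\kappa_u$ are small. Let $e_u$ be a unit section of $\Theta$ that is flat off a minimal chain $c_u$. The cycle $c_u+c_{u+1}$ bounds a region of area $O(\kappa_u+\kappa_{u+1})$. We choose the signs so that $e_u=e_{u+1}$ outside this region.

Take two vertical segments in one slot at time $s$, both disjoint from $c_s$. They are joined by a horizontal segment that misses $c_s$, since the rectangle is taller than $c_s$ is long. So there is a unit vector $\psi$ with $\tilde\psi=e_s$ outside a set of area $O(\kappa_s)$. Also $e_t$ is flat along the vertical segments crossing $\cR_t$, outside a set of area $O(\kappa_t)$. Therefore
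\[
\|M_I\|\geq\int_\Sigma\tilde\psi\,e_t-O(\kappa_t)\geq1-C\sum_{u\in I}\kappa_u .
\]

(c) Let $R_1$ be large, and then let $\delta_0$ be small in terms of $R_1$. First suppose that $R_1\leq|I|\leq2R_1$. The chain $c_s$ is short at time $t$ as well, so it meets $\alpha$ at most $C$ times. Thus $ve_s=\pm1$ changes sign at most $C$ times on $\alpha$. As in (b), the function $\tilde\psi e_s$ is constant on each of at most $C$ subrectangles of $\cR_s$ of full height, and these cover all but area $O(\delta_0)$. By Lemma \ref{l:equi}, the right-hand side of \eqref{e:avg} is as close as we wish to
\[
\Bigl(\frac1{|\alpha|}\int_\alpha ve_s\Bigr)\Bigl(\int_\Sigma\tilde\psi e_s\Bigr).
\]
This is an operator of rank one, so we can arrange that $\Delta(M_I)\leq10^{-4}$. By (b), we can also arrange that $\|M_I\|\geq1/2$ whenever $|I|\leq4R_1$.

Now cut a long interval into blocks with lengths in $[R_1,2R_1]$, and apply Lemma \ref{l:AP} with $\gamma=1/2$. A product of $j$ blocks has norm at least $12^{-j}$ and has $\Delta\leq10^{-4j}$. Since $R_1$ is large, this gives the first two inequalities. The third follows from Lemma \ref{l:AP}(b); an interval shorter than $R_1$ is merged into a neighbouring block.

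For the last inequality, replace $M_{I\cap J}$ by its rank one approximation $\widehat M$. By what we have just proved, this changes each of the three norms by a factor $1+O(e^{-c|I\cap J|})$. It remains to note that $\|A'\widehat MA\|\,\|\widehat M\|=\|A'\widehat M\|\,\|\widehat MA\|$ and $\|\widehat M\|\leq1$.

(d) By Remark \ref{r:short}, we may identify $L'$ with $L$ off the geodesics that join corresponding points. These geodesics are short at times $s$ and $t$. So, up to $O(\sigma^{-|I|})$, an entry of $M_I(P',L')\psi$ has the form
\[
\sum_{Q\subset U}\frac{h(Q)}{h(U)}(\tilde\psi v)(y_Q),
\]
where $y_Q$ is the point at which $\alpha$ crosses the horizontal midline of $Q$. Here $\tilde\psi$ is $\Theta$-flat along the midlines of $\cR_s$, and $v$ is $\Theta$-flat along $\alpha$, except at $C$ points or fewer.

Mark an $[s,i]$-cell if it contains a point of $P$, or if $\tilde\psi$ is not flat along its midline. Mark a $[j,t]$-cell in $U$ if $v$ is not flat in it. For each $i$ and each $j$, at most $C$ cells are marked.

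Let $m$ be the midpoint of $I$, rounded to an integer. The $Q$ that lie in a marked $[s,m]$-cell or a marked $[m,t]$-cell contribute $O(\sigma^{-|I|/2})$. For each other $Q$, let $i\geq s+R$ be least, and $j\leq t-R$ greatest, such that its $[s,i]$-cell and its $[j,t]$-cell are unmarked. We group the terms by $(i,j)$.

The $[s,i]$-cells that occur for a given $i$ define a vector of $E_i$, by parallel transport of $\tilde\psi$ and weighting by height. Its norm is at most $1$ if $i=s+R$, and at most $C\sigma^{s-i}$ otherwise. Likewise, the $[j,t]$-cells that occur for a given $j$ define a functional on $E_j$. Its norm is at most $1$ if $j=t-R$, and at most $C\sigma^{j-t}$ otherwise. The sum over the group $(i,j)$ is the corresponding coefficient of $M_{[i,j]}(P,L)$. By (c),
\[
\|M_{[i,j]}\|\leq C\sigma^{(i-s-R)/4}\sigma^{(t-R-j)/4}\|M_{I_{(R)}}\|
\quad\text{and}\quad \sigma^{-|I|/2}\leq C\sigma^{-R}\|M_{I_{(R)}}\| .
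\]
The group $(s+R,t-R)$ contributes at most $\|M_{I_{(R)}}\|$. Summing over the other groups gives (d).
\end{proof}

\section{Surgery on configurations of branch points}\label{s:surgery}

We now show that any two configurations with very small $\kappa$ can be joined while $\kappa$ stays small. Spare points travel in pairs, and replace the points that sit near the singularities.

Let $\delta>0$ be small, and put $D=\lceil8\log_2(1/\delta)\rceil$. Lengths are measured at the time under discussion. A point is \emph{regular} if it is at distance at least $\delta$ from $S$. Every geodesic ray contains a point at distance at least $3\delta$ from $S$ within $C_g\delta$ of its origin. To \emph{slide} a point is to move it horizontally by at most $C_g\delta$. A \emph{free pair} consists of two points on a vertical segment of length at most $C_g\delta$ that stays at distance at least $\delta^2$ from $S$.

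\begin{lemma}\label{l:steer}
Let $y\in\Sigma$. A pair that is free at time $u$ can be slid by at most $\delta^2$, staying on a common vertical segment, so that at time $u+D$ both points lie on the vertical leaf of $y$, within $\delta^4$ of $y$.
\end{lemma}
\begin{proof}
The vertical segment can be moved through a width $\delta^2/2$ without meeting $S$. One of the two points then sweeps out a horizontal segment. By Lemma \ref{l:equi}, this meets the vertical segment from $y$ of $d_{u+D}$-length $\delta^5$, since $\delta^7\sigma^D\geq1/\delta$. At time $u+D$ the other point is within $C_g\delta\sigma^{-D}$ of the first.
\end{proof}

In particular, in $D$ steps we can bring all free pairs to one regular point. We may then pair up their members again in any way we like.

\begin{lemma}\label{l:sort}
There is $J_0=J_0(g)\geq4g$ with the following property. If $\kappa_u(P,L)\leq\delta/100$, then the labels $1,\dots,n$ split into a \emph{residual set} of size at most $J_0$, and pairs that become free after slides at time $u$. The residual points and $\odd$ together bound a chain of length at most $\kappa_u$.
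\end{lemma}
\begin{proof}
A minimal chain matches the points of $P$ and $\odd$ in pairs. Declare residual the points matched with $\odd$. A matched pair of points of $P$ that contains a regular point lies in a Euclidean disc, so one slide makes it free.

For every other matched pair, slide each of its two points to a regular point. The regular points within $C_g\delta$ of $S$ are covered by $C_g$ Euclidean discs of radius $\delta/10$. This sorts these pairs into $C_g$ classes, according to the two discs reached. Two pairs $(p,p')$ and $(q,q')$ in the same class give the pairs $(p,q)$ and $(p',q')$, each of which can be made free. At most one pair in each class is left over. We leave it in its original position and declare it residual.
\end{proof}

Two regular points at distance at most $C_g\delta$ can be joined by a \emph{staircase}. This is a path of at most $N_0=N_0(g)$ alternately horizontal and vertical sides, each of length at most $\delta$, that stays at distance at least $\delta/C_g$ from $S$. Indeed, the components of the $\delta/(100g)$-neighbourhood of $S$ have diameter less than $\delta/4$, so they cannot separate the two points. The relevant part of their complement is covered by $C_g$ small Euclidean discs. Allowing sides of length zero, we may assume that the first and last sides are horizontal and distinct.

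We now fix an even $n\geq(2N_0+6)J_0$.

\begin{proposition}\label{p:surgery}
Let $t-s\geq10D$. For $j=1,2$, let $(P_j^-,L_j^-)$ have $\kappa_s\leq4^{-2D}\delta$, and let $(P_j^+,L_j^+)$ have $\kappa_t\leq4^{-2D}\delta$. Then there are $(P_j,L_j)$ such that:
\begin{enumerate}
\item[(i)] $(P_j,L_j)$ is obtained from $(P_j^-,L_j^-)$ by transport along horizontal paths of $d_s$-length at most $C\delta$, and from $(P_j^+,L_j^+)$ by transport along vertical paths of $d_t$-length at most $C\delta$;
\item[(ii)] $\sum_{u=s}^t\kappa_u(P_j,L_j)\leq C\delta D$;
\item[(iii)] corresponding points of $P_1$ and $P_2$ lie in the same $[s+4D,t-4D]$-cell, and $L_1,L_2$ correspond under transport. At time $(s+t)/2$, these points are at distance at least $\delta^2\sigma^{s-t}$ from the boundary of that cell.
\end{enumerate}
\end{proposition}

\begin{proof}
Call a tuple \emph{prepared} at time $u$ if its labels split into a residual set of size at most $J_0$ and pairs that become free after slides, and if the residual points and $\odd$ bound a chain of length at most $C_g\delta$ throughout $[u,u+2D]$. Define \emph{reverse prepared} by reversing time and exchanging the horizontal and vertical directions. By Lemma \ref{l:sort}, $P_j^-$ is prepared at $s$ and $P_j^+$ is reverse prepared at $t$.

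\emph{Step 1: a transition.} Let $P$ be prepared at $u$ and let $P'$ be reverse prepared at $u+4D$, with disjoint residual sets. We slide the points of $P$ so that each one ends on the vertical leaf of the point of $P'$ with the same label, within $C\delta$ of it at time $u+4D$.

At time $u+2D$, the residual points of $P$ and of $P'$ together bound a chain of length at most $C_g\delta$. Use it to match them in pairs. For a residual point $p$ of $P$, choose a regular point $y_p$ within $C_g\delta$ of $p$ on its horizontal leaf. For a residual point of $P'$, do the same on its vertical leaf. If $p$ is regular, take $y_p=p$. For each matched pair $(p,q)$, choose a staircase from $y_p$ to $y_q$.

At time $u$, make the pairs of $P$ free. Use Lemma \ref{l:steer} twice: first to pair them up again at time $u+D$, and then to deliver one pair to each horizontal side of each staircase at time $u+2D$. Send the unused pairs to a regular point. Slide the two members of each delivered pair onto the vertical leaves through the ends of its side. There are now three kinds of points.
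\begin{itemize}
\item The two points at the ends of a vertical side form a free pair.
\item If $p$ is residual for $P$, slide it to $y_p$. It forms a free pair with the point delivered there.
\item If $p$ is residual for $P'$, we arrange that the point delivered to $y_p$ has the label of $p$. This is possible because the residual sets are disjoint. We never move this point again.
\end{itemize}
All points not of the third kind are in free pairs. At time $u+3D$, pair them up as in $P'$. At time $u+4D$, deliver each pair to the horizontal segment provided by the reverse preparation of $P'$, and slide its members onto the required vertical leaves.

At each time in $[u,u+4D]$, the current points and $\odd$ bound a chain of length at most $C\delta$. The same holds for the final points, because later slides are no longer at earlier times.

\emph{Step 2: a common target.} Put $r=(s+t)/2$ and $H=(t-s)/2$. For each $z\in\odd$ we choose a point $x_z$. Move vertically from $z$ by at most $C_g\delta$ at time $s+2D$, and then horizontally by at most $C_g\delta$ at time $t-2D$. Each time, stop at distance at least $3\delta$ from $S$. The second move is negligible at the first time. So the $d_r$-ball of radius $\delta\sigma^{2D-H}$ about the point reached consists of points that are regular at both times.

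As in Lemma \ref{l:close}, the boundaries of the $[s+4D,t-4D]$-cells meet this ball in boundedly many segments. Choose $x_z$ in the concentric ball of half the radius, at $d_r$-distance at least $c\delta\sigma^{2D-H}$ from these boundaries. In the same way, choose a point $y$ that is regular at times $s+4D$ and $t-4D$, at $d_r$-distance at least $c\delta\sigma^{4D-H}$ from the boundaries.

Let $P^*$ have one point at each $x_z$, and all its other points at $y$. We choose the labels of the $x_z$ outside the four residual sets of the $P_j^\pm$.

Apply Step 1 from $P_j^-$ to $P^*$ on $[s,s+4D]$. The result is prepared at $t-4D$, and its pairs are already free. Apply Step 1 again, from this result to $P_j^+$ on $[t-4D,t]$. This defines $P_j$.

For $u\in[s+4D,t-4D]$, the set $P_j+\odd$ bounds a chain of length at most $C\delta(\sigma^{s+4D-u}+\sigma^{u-t+4D})$. With Remark \ref{r:short}, which supplies $L_j$, this proves (i) and (ii).

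The point of $P_j$ sent to $x_z$ has vertical error at most $\delta^4$ at time $s+2D$. Its later slides add up to at most $C\delta^2$, measured at time $t-2D$. So its $d_r$-distance from $x_z$ is at most $C\delta^2\sigma^{2D-H}$. Similarly, the points sent to $y$ are within $C\delta^2\sigma^{4D-H}$ of $y$. For small $\delta$ these errors are much smaller than the distances to the boundaries. This proves (iii).
\end{proof}

\section{The full transfer operator}\label{s:partition}

An \emph{$I$-cell of $B$} is a component $\omega$ of the preimage of a product of $2n$ $I$-cells of $\Sigma$. There are at most $C^{|I|+1}$ of them. Let $\sgn(\omega)$ be the product of the $2n$ signs. The cell determines an operator $M^\chi(\omega)$ for each colour. Put
\[
X(\omega)=\sgn(\omega)\bigotimes_\chi M^\chi(\omega)^{\otimes k},\qquad w(\omega)=\|X(\omega)\|=\prod_\chi\|M^\chi(\omega)\|^k .
\]
Let $\mathbf E_t$ be the direct sum of the spaces $\bigotimes_\chi(E_t^\chi)^{\otimes k}$ over all $[t,t]$-cells of $B$, with the supremum norm. Define
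\[
T_I=\sum_\omega X(\omega)\colon\mathbf E_s\to\mathbf E_t,\qquad Z_I=\sum_\omega w(\omega).
\]
The operators $T_I$ compose under concatenation of intervals. The weights are submultiplicative, and $\|T_I\|\leq Z_I$. We write $w_I(b)$ for the weight of the $I$-cell containing $b$.

Put $\kappa_u(b)=\max_\chi\kappa_u(P^\chi,L^\chi)$. Adding the chains of colours $0$ and $i$ gives the key inequality
\begin{equation}\label{e:twin}
d_u(p_i,p_i')\leq2\kappa_u(b).
\end{equation}
Call $b$ \emph{twinned} if $p_i'=p_i$ for all $i$ and all the $L^\chi$ are equal. Let $Z_I^\flat$ be the total weight of the $I$-cells that contain a twinned $b$ with $\kappa\leq2\delta_0$ on $I$.

\begin{notation}
Let $R_0,\eta_0$ be given by Proposition \ref{p:probe}(a) for the threshold $\delta_0$, and put $\ell_0=\lceil e^{\eta_0k/4}\rceil$.

We let the parameter $\delta$ of \S\ref{s:surgery} tend to $0$ as $k\to\infty$. Put $\eta=4^{-10D}\delta$, and let $R_*,\eta_*$ be given by Proposition \ref{p:probe}(a) for the threshold $\eta$. We let $\delta$ decrease so slowly that $D$, $R_*$ and $1/\eta_*$ are at most $\log k$. All terms $o(1)$ and $o(k)$ are uniform in $f$ and in the intervals concerned.
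\end{notation}

\subsection{Gluing.}

\begin{lemma}\label{l:glue}
Let $I_1,\dots,I_j\subset I$, with $j\geq0$, have disjoint interiors and lengths at least $20D$. Let $b_i\in B$ have $\kappa\leq\delta_0$ on $I_i$, and $\kappa\leq\eta$ at the ends of $I_i$. Then there is a twinned $b$, with $\kappa\leq2\delta_0$ on $I$, that is $(I_i)_{(5D)}$-close to $b_i$ for each $i$ and satisfies
\[
w_I(b)\geq e^{-(j+1)o(k)}\prod_iw_{I_i}(b_i).
\]
\end{lemma}
\begin{proof}
There is a tuple with $\kappa\equiv0$: put one point on each point of $\odd$, and all the others at a common point. Start with this tuple. Apply Proposition \ref{p:surgery} from left to right, in the gaps around the intervals $I_i'=(I_i)_{(5D)}$. We pass successively to the colour $0$ parts of $b_1,\dots,b_j$, and finally back to the starting tuple.

The hypothesis on $\kappa$ holds at each stage. Indeed, $b_i$ has $\kappa\leq4^{5D}\eta$ at the ends of $I_i'$, and the previous surgery changes $\kappa$ at the right end by at most $C\delta\sigma^{-10D}$. Let $b$ be the twinned configuration given by the result, perturbed if necessary to lie in a cell. The bound on $\kappa(b)$ and the closeness to $b_i$ follow from (i), (ii) and \eqref{e:twin}.

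Put $I_i''=(I_i)_{(6D)}$. Proposition \ref{p:probe}(d) gives $\|M^\chi_{I_i}(b_i)\|\leq(1+o(1))\|M^\chi_{I_i''}(b)\|$. Enlarge each gap between the $I_i''$ by $D$ on both sides, and treat the two end intervals of $I$ in the same way. On each of these intervals, $\sum\kappa_u(b)=O(\delta D)=o(1)$. So its operator has norm $1-o(1)$, by Proposition \ref{p:probe}(b). We conclude by applying the last inequality of Proposition \ref{p:probe}(c) to the $2j$ overlaps.
\end{proof}

A time $u\in I_{(R_0)}$ is \emph{bad} for an $I$-cell if $\|M^\chi_{[u-R_0,u+R_0]}\|\leq1-\eta_0$ for some $\chi$. If $u\in I_{(R_0)}$ is not bad, then every point of the cell has $\kappa_u\leq\delta_0$.

\begin{proposition}\label{p:Z}
Let $I,J$ be adjacent intervals of length at most $3\ell_0$. Then
\[
Z_I\geq e^{-o(k)},\qquad Z_I\leq e^{o(k)}Z_I^\flat,\qquad Z_IZ_J\leq e^{o(k)}Z_{I\cup J}.
\]
For large $k$, the $I$-cells with a bad time have total weight at most $e^{-\eta_0k/2}Z_I$.
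\end{proposition}
\begin{proof}
The first inequality is the case $j=0$ of Lemma \ref{l:glue}.

For an interval $I'$, let $G(I')$ be the total weight of the $I'$-cells that contain some $b$ with $\kappa\leq\delta_0$ on $I'$. Define $W(I')$ in the same way, requiring also that $\kappa\leq\eta$ at both ends.

Given such a $b$, cut $I'$ at the first and last times at which $\kappa\leq\eta$. A discarded end of length $m$ has weight at most $(1-\eta_*)^{k\lfloor m/(2R_*+1)\rfloor}$, and there are at most $C^{m+1}$ choices for it. The sum over $m$ is $e^{o(k)}$. A middle part shorter than $20D$ contributes at most $e^{o(k)}$. Hence
\[
G(I')\leq e^{o(k)}\max\{1,\,W(I'') : I''\subset I',\ |I''|\geq20D\}.
\]
By Lemma \ref{l:close}, the $I$-cell produced by Lemma \ref{l:glue} determines each of the original cells up to $C^D$ choices. So, for subintervals $I_1,\dots,I_j$ of $I$ with disjoint interiors,
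\begin{equation}\label{e:G}
\prod_iG(I_i)\leq e^{(j+1)o(k)}Z_I^\flat .
\end{equation}

Given any $I$-cell, choose a maximal family of disjoint windows $[u-R_0,u+R_0]$ centred at bad times. Let $j$ be their number. Remove the $(2R_0+1)$-neighbourhoods of their centres and of the ends of $I$. At most $j+1$ intervals remain, and $\kappa\leq\delta_0$ on them. Each window has weight at most $e^{-\eta_0k}$, and the removed parts can be filled in at most $C^{j+1}$ ways. By \eqref{e:G}, the cells with a given $j$ have total weight at most
\[
\bigl(3\ell_0\,e^{-\eta_0k+o(k)}\bigr)^j\,e^{o(k)}Z_I^\flat .
\]
Summing over $j\geq0$ gives the second inequality, and summing over $j\geq1$ gives the last statement. For the third inequality, decompose an $I$-cell and a $J$-cell in this way, and apply \eqref{e:G} in $I\cup J$.
\end{proof}

\subsection{Positivity.}

\begin{proposition}\label{p:lower}
If $|I|\leq2\ell_0$, then $\|T_I\|\geq e^{-o(k)}Z_I$.
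\end{proposition}
\begin{proof}
Extend $I$ by $\lceil\sqrt k\rceil$ at both ends, to an interval $I^+$. Sort the cells counted by $Z^\flat_{I^+}$ according to their restrictions $\omega^-,\omega^+$ to the two added intervals. There are $e^{o(k)}$ classes. By Proposition \ref{p:Z}, one class $\Omega$ has weight at least $e^{-o(k)}Z_{I^+}$.

For each $\chi$, choose a unit vector $\psi_\chi$ at which $M^\chi(\omega^-)$ attains its norm. Choose a unit functional $\varphi_\chi$ with $\|\varphi_\chi M^\chi(\omega^+)\|=\|M^\chi(\omega^+)\|$. Consider
\[
\Xi=\sum_\omega\sgn(\omega)\prod_\chi\varphi_\chi\bigl(M^\chi(\omega)\psi_\chi\bigr)^k ,
\]
summed over \emph{all} $I^+$-cells with the restrictions $\omega^\pm$. This is a matrix coefficient of $T_I$ between a vector and a functional of norm at most $1$. So $\Xi\leq\|T_I\|$.

Suppose that $\omega$ has no bad time. By \eqref{e:twin}, each $p_i$ is $I$-close to $p_i'$. The cells $\omega^\pm$ contain twinned configurations, so $p_i$ and $p_i'$ lie in the same rectangle at each end of $I$. Both rectangles contain the short geodesic from $p_i$ to $p_i'$. So the two points lie in the same $I$-cell, and hence in the same $I^+$-cell. Thus $\sgn(\omega)=1$. Since $k$ is even, the term of $\omega$ is nonnegative.

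Suppose that $\omega\in\Omega$. Again $\sgn(\omega)=1$. Replace $M^\chi(\omega^\pm)$ by their rank one approximations. Proposition \ref{p:probe}(c) then gives $|\varphi_\chi(M^\chi(\omega)\psi_\chi)|\geq(1-o(1))\|M^\chi(\omega)\|$.

Therefore $\Xi\geq(e^{-o(k)}-e^{-\eta_0k/2})Z_{I^+}$. Finally, $Z_{I^+}\geq e^{-o(k)}Z_I$ by Proposition \ref{p:Z}.
\end{proof}

\subsection{Loss of memory.}

Let $|I|=\ell_0$, and put $R=\lceil\xi k\rceil$ for a small constant $\xi>0$. Two $I$-cells of $B$ \emph{meet} if they have the same restriction to some subinterval of $I_{(R_0)}$ of length $R$. A cell is \emph{singular} if its closure contains a configuration with a branch point in $S$.

\begin{lemma}\label{l:meet}
If $\xi$ is small and $k$ is large, then the sum of $w(\omega_1)w(\omega_2)$ over the pairs that do not meet is at most $e^{-ck}Z_I^2$. The singular cells have total weight at most $e^{-ck}Z_I$.
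\end{lemma}
\begin{proof}
Fix a point in each cell. By Proposition \ref{p:Z}, we may discard the pairs in which either cell has a bad time.

We may also discard the pairs for which some subinterval of length $R$ contains no time at which both points have $\kappa\leq\eta$. Indeed, the product of the two weights on that subinterval is then at most $(1-\eta_*)^{k\lfloor R/(2R_*+1)\rfloor}\leq e^{-k^{3/2}}$. By Proposition \ref{p:Z}, these pairs have total weight at most $\ell_0C^Re^{-k^{3/2}+o(k)}Z_I^2$.

Let $W$ be the total weight of the remaining pairs that do not meet. Put $r_i=s+ik^2$ for $1\leq i\leq m$, where $m=\lfloor\ell_0/k^2\rfloor-1$.

Take such a pair and an index $i$. Choose four times at which both points have $\kappa\leq\eta$: one within $R$ of each end of $I_{(R_0)}$, one in $[r_i-2R,r_i-R]$, and one in $[r_i+R,r_i+2R]$. These times bound two intervals, one on each side of $r_i$. Apply Lemma \ref{l:glue} to each of the two points with these intervals. In the middle gap, use Proposition \ref{p:surgery} for both points at once.

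We obtain a new pair of $I$-cells. Its weight is at least $e^{-o(k)}$ times the old one. For fixed $i$, it determines the old pair up to $C^R$ choices, by Lemma \ref{l:close}.

We claim that a new pair cannot arise from two different indices $i$ and $i'$. Suppose that it does. By (iii) for $i'$, the two new cells have the same restriction to $[r_{i'}-R,r_{i'}+R]$. Moreover, they contain configurations whose points are at $d_{r_{i'}}$-distance at least $e^{-Ck}$ from the boundary of that restriction. In the same metric, the new cells have diameter $O(\sigma^{-k^2})$, and the old points for $i$ are within $O(\sigma^{-k^2/2})$ of them. So the old cells for $i$ have that same restriction, sign systems included by Remark \ref{r:short}. They meet, which is a contradiction.

Hence $m\,e^{-o(k)}C^{-R}W\leq Z_I^2$. Choosing $\xi$ so that $C^R\leq e^{\eta_0k/10}$ proves the first statement.

The second is proved in the same way, with single cells in place of pairs. The last step now shows that every branch point in the closure of the old cell stays away from the sides at time $r_{i'}$. This is impossible for a singular cell, because the sides contain $S$.
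\end{proof}

\begin{proposition}\label{p:Delta}
If $|I|=\ell_0$ and $k$ is large, then $\Delta(T_I)\leq e^{-ck}Z_I^2$.
\end{proposition}
\begin{proof}
Take unit vectors $v,v'$ and unit functionals $\varphi,\varphi'$. We must bound
\begin{equation}\label{e:minor}
\sum_{\omega,\omega'}\varphi(X(\omega)v)\,\varphi'(X(\omega')v')-\sum_{\omega,\omega'}\varphi(X(\omega)v')\,\varphi'(X(\omega')v).
\end{equation}
By Proposition \ref{p:Z} and Lemma \ref{l:meet}, we may restrict both sums to the pairs that meet and have no bad time.

For such a pair, let $J$ be the first interval on which the two cells meet. Exchange their parts before $J$. This preserves $J$ and creates no bad time, since $|J|>2R_0$. So it is an involution on the set of these pairs.

In $X(\omega)$ and $X(\omega')$, replace each common factor $M_J^\chi$ by a rank one approximation that depends only on the common restriction. After this replacement, the involution matches the terms of the two sums in \eqref{e:minor} exactly.

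By Proposition \ref{p:probe}(c), the replacement changes $X(\omega)$ by at most $Cke^{-cR}$ times the weight of $\omega$ on $I_{(R_0)}$. The total error is therefore at most $Cke^{-cR}Z_{I_{(R_0)}}^2$. This is at most $e^{-cR+o(k)}Z_I^2$ by Proposition \ref{p:Z}.
\end{proof}

Fix a large $k$. Replace $f$ by a further power, keeping $\sigma$ and the rectangles, so that $\ell=q\ell_0$ with $q\in\mathbb N$. Cut $[0,\ell]$ into $q$ \emph{blocks} of length $\ell_0$, and let $\mathcal Z$ be the product of their numbers $Z_I$. The map $f$ induces an isometry $\mathbf E_\ell\to\mathbf E_0$. Let $\mathbf T$ be its composite with $T_{[0,\ell]}$.

For consecutive blocks, Propositions \ref{p:Z} and \ref{p:lower} give $\|T_{I\cup J}\|\geq e^{-o(k)}\|T_I\|\|T_J\|$. With Proposition \ref{p:Delta}, this allows us to apply Lemma \ref{l:AP}(a) to all powers of $\mathbf T$, with $\gamma=e^{-o(k)}$. Also $|\mu_1\mu_2|\leq\Delta(\mathbf T)\leq e^{-ckq}\mathcal Z^2$. We conclude that
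\begin{equation}\label{e:gap}
|\mu_1(\mathbf T)|\geq e^{-o(k)q}\mathcal Z,\qquad|\mu_2(\mathbf T)|\leq e^{-ckq}\mathcal Z .
\end{equation}

\section{Action on homology}\label{s:homology}

We now compare $\mathbf T$ with the action of $f$ on homology, taken with real coefficients.

Fix $z\in S$ and a prong $o$ at $z$. For a set $\cA$ of labels of branch points and probes, let $\cC_\cA$ be the space of configurations of the following kind. The points in $\cA$ lie in $\Sigma\setminus z$, the other branch points are at $z$, and the other probes are omitted. We keep the sign systems, and the condition that a probe of colour $\chi$ avoids $P^\chi$. In the definition of $\cL$, each omitted probe of colour $\chi$ contributes the stalk of $L^\chi$ in the direction $o$.

Put $\theta=\lambda^Ke^{-ckq}\mathcal Z$, with $c$ small. In particular, we require $\theta\geq\lambda^K|\mu_2(\mathbf T)|$.

\begin{lemma}\label{l:lef}
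As $m\to\infty$, the Lefschetz number of $f^m$ on $H_*^{BM}(\cC_\cA;\cL)$ is $\lambda^{Km}\tr\mathbf T^m+O(\theta^m)$ if $\cA$ contains all labels. Otherwise it is $O(\theta^m)$.
\end{lemma}
\begin{proof}
Implied constants in this proof may depend on $k$ and $f$, but not on $m$.

Compactify $\cC_\cA$ by allowing all collisions, and allowing points to lie at $z$. Take the double cover of $\cC_\cA$ defined by $\cL$, and add one point over each new point. This gives a compact polyhedron with an involution, whose anti-invariant homology is $H_*^{BM}(\cC_\cA;\cL)$. Apply the Lefschetz--Hopf theorem to the two lifts of $f^m$. It expresses the Lefschetz number as a sum of local terms over the finitely many fixed configurations.

Each local term depends only on the germs of $f^m$ and $\cL$. Up to topological conjugacy and sign, these germs fall into finitely many types, independently of $m$. So the local terms are bounded.

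Call a probe of colour $\chi$ \emph{free} if it avoids $P^\chi\cup S$. A free probe at $x$ splits off a factor $\R^2$ of the germ. It contributes the index of $x$ times the action on $L_x^\chi$. This is minus the action on $\Theta_x$. For a fixed point $b\in B$, let $A_\chi(b)$ be the sum of these contributions over all free positions.

Call a $[0,m\ell]$-cell of $B$ \emph{closed} if $f^m$ takes its restriction at time $m\ell$ to its restriction at time $0$. The closure of a closed cell contains exactly one fixed point. Every fixed point $b$ lies in the closure of a closed cell $\omega$, because $f$ preserves each sector at each singularity. Regular periodic points avoid the sides. So this is a bijection between the fixed points with no branch point in $S$ and the closed cells whose fixed point has this property. The index of such a $b$ is $\sgn(\omega)$.

Use $f^m$ to identify the target of $M^\chi(\omega)$ with its source. Its trace is a sum over the closed cells $Q$ of $\Sigma$. With boundedly many exceptions, $Q$ contains no branch point and has a free fixed point $x$. Such a $Q$ contributes to exactly one diagonal entry, and its contribution is $\lambda^{-m}$ times the action on $\Theta_x$. Hence
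\[
A_\chi(b)=-\lambda^m\tr M^\chi(\omega)+O(1).
\]

If $\cA$ contains all labels, the configurations with no branch point in $S$ and all probes free contribute $\sum\sgn(\omega)\prod_\chi A_\chi(b)^k$. A probe that is not free has only boundedly many possible positions. So, in both cases of the lemma, the error is bounded by a constant times
\[
\lambda^{Km}\Bigl(\sum_{\omega\text{ singular}}w(\omega)+\max_{(j_\chi)\neq0}\ \sum_\omega\prod_\chi\|M^\chi(\omega)\|^{k-j_\chi}\lambda^{-mj_\chi}\Bigr),
\]
where $0\leq j_\chi\leq k$. Both sums are at most the product of the corresponding sums over the $mq$ blocks.

On one block $I$, the first sum is at most $e^{-ck}Z_I$ by Lemma \ref{l:meet}. For the second, put $\tau=\sigma^{-\ell_0}$. If $\|M^\chi\|\geq\tau^{1/2}$ for all $\chi$, then $\prod_\chi\|M^\chi\|^{k-j_\chi}\tau^{j_\chi}\leq\tau^{1/2}w(\omega)$. Otherwise this product is at most $\tau^{k/2}$. So the second sum on one block is at most $\tau^{1/2}Z_I+C^{\ell_0+1}\tau^{k/2}$, which is at most $e^{-ck}Z_I$ for large $k$.
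\end{proof}

It remains to exclude cancellation between different degrees. Let $\Sigma'$ be the real blow-up of $\Sigma$ at $z$, with the boundary point $o$ removed. Define $\cC'_\cA$ like $\cC_\cA$, but let the points of $\cA$ range over $\Sigma'$. This is a manifold with boundary whose interior is $\cC_\cA$. The local system and the action of $f$ extend to it. The next lemma is the coloured version of \cite[Theorem A(a)]{BPS}.

\begin{lemma}\label{l:degree}
$H_*^{BM}(\cC'_\cA;\cL)$ is concentrated in degree $|\cA|$.
\end{lemma}
\begin{proof}
Choose $2g$ disjoint open arcs with ends at $o$, whose complement in $\Sigma'$ is a closed half-plane. Stratify by the set of points that lie in the half-plane. If this set is nonempty, translating these points vertically splits off a factor $[0,\infty)$ of the stratum. Its Borel--Moore homology then vanishes. The remaining stratum consists of configurations in the arcs, and is a disjoint union of open cells of dimension $|\cA|$.
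\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Call an eigenvalue \emph{large} if its modulus exceeds $\theta$.

Stratify $\cC'_\cA$ by the set $\cA'\subset\cA$ of points in the interior. The boundary of $\Sigma'$ is an open interval, and $f$ preserves its orientation. So each stratum is a disjoint union of $f$-invariant products of $\cC_{\cA'}$ with open cells. Up to sign, the eigenvalues of $f$ on its homology are those for $\cC_{\cA'}$.

Suppose that no $\cC_{\cA'}$ with $\cA'\subsetneq\cA$ has a large eigenvalue. By the long exact sequences, $\cC_\cA$ and $\cC'_\cA$ have the same large eigenvalues in each degree. By Lemma \ref{l:degree}, these occur only in degree $|\cA|$, so they cannot cancel in the Lefschetz numbers.

By induction on $|\cA|$ and Lemma \ref{l:lef}, there are no large eigenvalues when $\cA$ is a proper subset of the labels. For the full set, Lemma \ref{l:lef} and \eqref{e:gap} show that there is exactly one. It is $\lambda^K\mu_1(\mathbf T)$, it is simple, and it occurs in degree $N$.

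Finally, stratify $\cC$ by the set of points at $z$. The strata are spaces $\cC_\cA$, so the same conclusion holds for $\cC$. By \eqref{e:gap},
\[
|\mu_1(\rho_{n,k}(f))|\geq e^{(c-o(1))kq}\,|\mu_2(\rho_{n,k}(f))| .
\]
Since $q\geq\log\lambda/(\ell_0\log4)$, and $\ell_0$ does not depend on $f$, this proves the theorem.
\end{proof}

\section{Relation to Anosov representations}\label{s:anosov}

We use the following known results.
\begin{itemize}
\item A convex cocompact subgroup $G$ is word hyperbolic, and its orbit maps to Teichm\"uller space are quasi-isometric embeddings. For some $\epsilon>0$, all its elements of infinite order are $\epsilon$-cobounded pseudo-Anosov classes \cite{FM,KL}.
\item A representation $\rho$ of a word hyperbolic group is projective Anosov if $\log|\mu_1/\mu_2|(\rho(\gamma))\geq c|\gamma|_\infty-c'$ for all $\gamma$, where $|\gamma|_\infty$ is the stable word length \cite[Proposition 1.2]{KP}.
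\item A finitely generated, undistorted, purely pseudo-Anosov subgroup of a mapping class group is convex cocompact \cite{BBKL}.
\item An infinite discrete projective Anosov subgroup of $PGL_d(\R)$ that preserves a properly convex open set acts convex cocompactly on some strictly convex domain with $C^1$ boundary \cite[Theorem 1.4]{DGK}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{B}]
If $\Sigma$ is closed, take $\rho_j=\rho_{n,2j}$.

If $\Sigma$ has punctures, choose a characteristic finite cover that is ramified to order at least $4$ over each puncture. Let $\widetilde\Sigma$ be this cover with its punctures filled in, so that it has genus at least $2$. Let $\Gamma$ be the deck group. The lifts of mapping classes form an extension of $\MCG(\Sigma)$ by $\Gamma$, which acts on the lattice $V$ of $\rho_{n,2j}$ for $\widetilde\Sigma$. Let $\rho_j$ be the resulting action of $\MCG(\Sigma)$ on $(V\otimes V)^\Gamma$.

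An $\epsilon$-cobounded class $f$ lifts to a pseudo-Anosov class of $\widetilde\Sigma$ with the same stretch factor. The lift is $\epsilon'$-cobounded, where $\epsilon'$ depends only on $\epsilon$ and the cover. A power of the lift commutes with $\Gamma$, so $\Gamma$ acts on its leading eigenline by signs. The square of that line is therefore $\Gamma$-invariant. Hence the conclusion of Theorem \ref{A} holds for $\rho_j$ as well.

Now let $G$ be convex cocompact, and let $j$ be large. The translation length of $f$ on Teichm\"uller space is $\log\lambda(f)$. So $\log\lambda(f)\geq c|f|_\infty$ for all $f\in G$ of infinite order. Elements of finite order have stable length zero. Theorem \ref{A} and \cite{KP} show that $\rho_j|_G$ is projective Anosov.

Conversely, suppose that $\rho_j|_G$ is projective Anosov. Then $\log\|\rho_j(\gamma)\|$ grows linearly in the word length of $\gamma$ in $G$. It is bounded above by a multiple of the word length in $\MCG(\Sigma)$, so $G$ is undistorted. Apply \cite{BBKL} to a torsion-free subgroup of finite index.
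\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
The kernel of the Anosov representation $\rho_j|_G$ is finite. Mapping class groups are residually finite, so this kernel injects into a finite quotient of $\MCG(\Sigma)$. Let $\tau$ be the regular representation of that quotient. Since $\det\rho_j=\pm1$, the largest singular value of $\rho_j|_G$ grows exponentially. So $\rho_j\oplus\tau$ is still projective Anosov on $G$.

Its symmetric square is projective Anosov too. It contains both $\tau$ and the trivial representation, so it is projectively faithful on $G$. It preserves the cone of positive definite forms, and \cite{DGK} applies.
\end{proof}

\section*{Appendix A: products of operators of almost rank one}

For a linear map $A$ between finite-dimensional real normed spaces, put
\[
\Delta(A)=\sup|\varphi(Av)\varphi'(Av')-\varphi(Av')\varphi'(Av)|,
\]
where the supremum is over unit vectors $v,v'$ and unit functionals $\varphi,\varphi'$.

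We have $\Delta(A'A)\leq\Delta(A')\Delta(A)$. To see this, expand $Av$ and $Av'$ in an Auerbach basis of their span, and extend the dual basis by the Hahn--Banach theorem. Applying this to powers gives $|\mu_1\mu_2|\leq\Delta(A)$ for an endomorphism.

Choose unit $v,\varphi$ with $\varphi(Av)=\|A\|$. The \emph{rank one approximation} $\widehat A=(Av)\otimes(\varphi A)/\|A\|$ satisfies $\|\widehat A\|=\|A\|$ and $\|A-\widehat A\|\leq\Delta(A)/\|A\|$.

The following is a form of the avalanche principle \cite{GS}, with constants independent of the dimension and of the norm.

\begin{lemma}\label{l:AP}
Let $0<\gamma\leq1$. Suppose that nonzero maps $A_1,\dots,A_j$ satisfy
\[
\Delta(A_i)\leq\gamma^2\|A_i\|^2/100\qquad\text{and}\qquad\|A_{i+1}A_i\|\geq\gamma\|A_{i+1}\|\|A_i\| .
\]
Then:
\begin{enumerate}
\item[(a)] $\|A_j\cdots A_1\|\geq(\gamma/3)^j\prod_i\|A_i\|$;
\item[(b)] $\|A_j\cdots A_1\|\geq(\gamma/12)^2\,\|A_j\cdots A_{i+1}\|\,\|A_i\cdots A_1\|$ for $1\leq i<j$.
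\end{enumerate}
\end{lemma}
\begin{proof}
Normalise so that $\|A_i\|=1$, and write $\widehat A_i=v_i\otimes\varphi_i$ with $v_i,\varphi_i$ of norm $1$. Then $|\varphi_{i+1}(v_i)|\geq0.97\gamma$.

Let $K_i=\{v\neq0:|\varphi_i(v)|\geq\gamma\|v\|/2\}$. For $v\in K_i$ we have $A_iv=\varphi_i(v)(v_i+e)$ with $\|e\|\leq\gamma/50$. Hence
\[
\|A_iv\|\geq\gamma\|v\|/3\qquad\text{and}\qquad|\varphi_{i+1}(A_iv)|\geq0.9\gamma\|A_iv\| .
\]
This proves (a).

Now let $|\varphi_{i+1}(v)|\geq0.9\gamma\|v\|>0$, and put $A=A_j\cdots A_{i+1}$. The ball of radius $\gamma\|v\|/4$ about $v$ lies in $K_{i+1}$. On this ball, $\|Av'\|$ is within $2\%$ of $|\phi(v')|$, where $\phi=\varphi_jA_{j-1}\cdots A_{i+1}$. The functional $\phi$ does not vanish on the ball, so $|\phi(v')|\leq2|\phi(v)|$ there. It follows that $\|Av\|\geq(\gamma/12)\|A\|\|v\|$.

To obtain (b), start from a unit vector with $|\varphi_1(v)|=1$, and apply this estimate to each of the two factors.
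\end{proof}

\begin{thebibliography}{99}
\bibitem{BB} G.~Band and P.~Boyland. \emph{The Burau estimate for the entropy of a braid}. Algebr. Geom. Topol. 7, 2007.
\bibitem{BBKL} M.~Bestvina, K.~Bromberg, A.~Kent and C.~Leininger. \emph{Undistorted purely pseudo-Anosov groups}. J. Reine Angew. Math. 760, 2020.
\bibitem{Big} S.~Bigelow. \emph{Braid groups are linear}. J. Amer. Math. Soc. 14, 2001.
\bibitem{BPS} C.~Blanchet, M.~Palmer and A.~Shaukat. \emph{Heisenberg homology on surface configurations}. ArXiv:2109.00515.
\bibitem{BoPS} J.~Bochi, R.~Potrie and A.~Sambarino. \emph{Anosov representations and dominated splittings}. J. Eur. Math. Soc. 21, 2019.
\bibitem{DGK} J.~Danciger, F.~Gu\'eritaud and F.~Kassel. \emph{Convex cocompact actions in real projective geometry}. Ann. Sci. \'Ec. Norm. Sup\'er. 57, 2024.
\bibitem{DRM} M.~De Renzi and J.~Martel. \emph{Homological construction of quantum representations of mapping class groups}. ArXiv:2212.10940.
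\bibitem{DM} R.~Detcherry and J.~Martel. \emph{On kernels of homological representations of mapping class groups}. ArXiv:2405.06748.
\bibitem{EJ} J.~K.~Egsgaard and S.~F.~J{\o}rgensen. \emph{The homological content of the Jones representations at $q=-1$}. ArXiv:1402.6059.
\bibitem{FM} B.~Farb and L.~Mosher. \emph{Convex cocompact subgroups of mapping class groups}. Geom. Topol. 6, 2002.
\bibitem{GV} I.~Gessel and G.~Viennot. \emph{Binomial determinants, paths, and hook length formulae}. Adv. Math. 58, 1985.
\bibitem{GS} M.~Goldstein and W.~Schlag. \emph{H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions}. Ann. of Math. 154, 2001.
\bibitem{GW} O.~Guichard and A.~Wienhard. \emph{Anosov representations: domains of discontinuity and applications}. Invent. Math. 190, 2012.
\bibitem{Had} A.~Hadari. \emph{Homological eigenvalues of lifts of pseudo-Anosov mapping classes to finite covers}. ArXiv:1712.01416.
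\bibitem{KLP} M.~Kapovich, B.~Leeb and J.~Porti. \emph{A Morse lemma for quasigeodesics in symmetric spaces and Euclidean buildings}. Geom. Topol. 22, 2018.
\bibitem{KP} F.~Kassel and R.~Potrie. \emph{Eigenvalue gaps for hyperbolic groups and semigroups}. J. Mod. Dyn. 18, 2022.
\bibitem{KL} A.~Kent and C.~Leininger. \emph{Shadows of mapping class groups: capturing convex cocompactness}. Geom. Funct. Anal. 18, 2008.
\bibitem{Kra} D.~Krammer. \emph{Braid groups are linear}. Ann. of Math. 155, 2002.
\bibitem{Lab} F.~Labourie. \emph{Anosov flows, surface groups and curves in projective space}. Invent. Math. 165, 2006.
\bibitem{Law} R.~Lawrence. \emph{Homological representations of the Hecke algebra}. Comm. Math. Phys. 135, 1990.
\bibitem{Liu} Y.~Liu. \emph{Virtual homological spectral radius of surface automorphisms}. J. Amer. Math. Soc. 33, 2020.
\bibitem{Mas} H.~Masur. \emph{Hausdorff dimension of the set of nonergodic foliations of a quadratic differential}. Duke Math. J. 66, 1992.
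\bibitem{McM} C.~McMullen. \emph{Entropy on Riemann surfaces and the Jacobians of finite covers}. Comment. Math. Helv. 88, 2013.
\end{thebibliography}

\end{document}
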